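\documentclass[11pt]{amsart}
\usepackage[top=1in, bottom=1.25in, left=1.25in, right=1.25in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\E{\mathbb E}
\def\M{\mathcal M}
\def\Q{\mathcal Q}
\def\D{\mathcal D}
\def\B{\mathcal B}
\def\rf{\mathfrak r}
\def\n{\mathsf n}
\def\vol{\mathrm{vol}}
\def\dist{\mathrm{dist}}
\def\SL{\mathrm{SL}}
\def\SO{\mathrm{SO}}
\def\Sp{\mathrm{Sp}}
\def\KL{\mathrm{KL}}
\def\Leb{\mathrm{Leb}}

\title{Optimal density of Teichm\"uller curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37D40; Secondary 32G15, 37A17\\
\emph{Key words and phrases: Teichm\"uller curves, effective density,
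Margulis function, entropy.}}

\begin{document}
\maketitle

\begin{abstract}
We prove that Teichm\"uller curves are polynomially dense in every affine
invariant submanifold without rel, and we find the optimal exponent for
almost every point. Such submanifolds include the minimal strata
$\mathcal H(2g-2)$ and the principal strata of quadratic differentials. If
the curves have codimension $d$ then, outside finitely many proper invariant
submanifolds, each curve $Y$ passes within $\vol(Y)^{-1/d+\varepsilon}$ of
all points but a set of polynomially small measure. Polynomial density was
known in $\mathcal H(2)$ by work of Tang. The proof combines a Margulis
function, an entropy argument that takes the place of a restricted
projection theorem, and the spectral gap of the ambient manifold.
\end{abstract}

\section{Introduction}

The closed orbits of $G=\SL(2,\R)$ in a stratum of translation surfaces,
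which we call Teichm\"uller curves, are the counterparts of periodic orbits
in a homogeneous space. Eskin--Mirzakhani--Mohammadi \cite{EMM} proved that
a sequence of them equidistributes in an affine invariant submanifold $\M$
unless infinitely many lie in a smaller one. Their proof rests on the measure
classification of Eskin--Mirzakhani \cite{EM} and gives no rate.

In homogeneous spaces rates are known. Einsiedler--Margulis--Venkatesh
\cite{EMV} treated arithmetic quotients. Lindenstrauss--Mohammadi \cite{LM}
and Ohm--Sanchez \cite{OS} proved polynomial density of periodic orbits in
quotients of $\SO(3,1)$ and $\SO(n,1)$, with no arithmetic hypothesis and no
spectral gap on the orbit. Our main result is a density theorem of this kind
for Teichm\"uller curves in all genera, with a sharp exponent.

We say that $\M$ has \emph{no rel} if its tangent space injects into absolute
cohomology. All our surfaces have area one, so Teichm\"uller curves in such an
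$\M$ have real codimension
\[
d=4\,\mathrm{rank}(\M)-4 .
\]
We write $m$ for the affine probability measure on $\M$, $\dist$ for the
Avila--Gou\"ezel--Yoccoz distance, and $\vol(Y)$ for the volume of a closed
orbit $Y$ with respect to a fixed Haar measure on $G$.

\begin{thm}\label{thm:main}
Let $\M$ be an affine invariant submanifold of rank at least two with no rel,
and let $0<\varepsilon<1/d$. There is a finite union $\M_\varepsilon$ of
proper affine invariant submanifolds of $\M$ such that every Teichm\"uller
curve $Y\subset\M$ not contained in $\M_\varepsilon$ satisfies
\[
m\big\{x\in\M:\dist(x,Y)>\vol(Y)^{-1/d+\varepsilon}\big\}
\le \vol(Y)^{-\kappa_\M\varepsilon/2}.
\]
Here $\kappa_\M>0$ is the spectral exponent of $\M$, see
Equation~\eqref{eq:gap}.
\end{thm}

The exponent $1/d$ is best possible, since the $\rho$-neighborhood of $Y$
meets a compact set in measure $O(\rho^d\vol(Y))$. With a smaller exponent,
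no point needs to be excluded.

\begin{cor}\label{cor:dense}
There are $\kappa>0$ and a finite union $\M'$ of proper affine invariant
submanifolds such that, for every compact $K\subset\M$, every $x\in K$ and
every Teichm\"uller curve $Y\subset\M$ not contained in $\M'$,
\[
\dist(x,Y)\ll_K\vol(Y)^{-\kappa}.
\]
\end{cor}

The theorem applies to each component of $\mathcal H(2g-2)$, where $d=4g-4$.
Through the orientation double cover it applies to each component of a stratum
of quadratic differentials whose singularities all have odd order. This
includes the principal stratum in genus $g\ge2$, where $d=12g-16$. A
submanifold of $\M$ also has no rel, so the theorem can be applied again to
the components of $\M_\varepsilon$ of rank at least two.

Polynomial density for $\M=\mathcal H(2)$ is due to Tang \cite{Tang}, who uses
McMullen's classification in genus two to pass to a homogeneous space. Related
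work of Rached \cite{Rached} gives a separation estimate for horocycle orbits
in genus two, and Sanchez \cite{Sanchez} proved effective equidistribution for
measures of large dimension on unstable leaves. We know of no earlier rate for
Teichm\"uller curves that holds in every genus, and of no earlier optimal
exponent. Our method has two limitations. It uses compactness, so
$\M_\varepsilon$ is not explicit, and it does not cover manifolds with rel.

Theorem~\ref{thm:main} follows from the next statement, which computes the
dimension of a large Teichm\"uller curve at every polynomial scale. It says
that the curve looks full dimensional down to the scale $\vol(Y)^{-1/d}$ and
looks like a single orbit below it.

\begin{thm}\label{thm:dim}
Let $\M$ be as above and let $Y_i\subset\M$ be Teichm\"uller curves, with
invariant probability measures $\mu_i$. Assume that no proper affine invariant
submanifold contains infinitely many terms of the sequence. Fix $r>0$ and put
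$\rho_i=\vol(Y_i)^{-r}$. If $x$ has law $\mu_i$, then
\[
\frac{\log\mu_i(B(x,\rho_i))}{\log\vol(Y_i)}\longrightarrow -3r-\min\{dr,1\}
\qquad\text{in probability.}
\]
\end{thm}

\textbf{Overview of the proof}. We adapt the scheme of Ohm--Sanchez \cite{OS},
which originates in \cite{LM}: control the nearby sheets of $Y$ with a
Margulis function, move their dimension into the expanding direction, and
finish with the spectral gap of the ambient space.

Step 1: A vector transverse to a $G$-orbit is a pair $w=(w_1,w_2)$ of
cohomology classes. In Section~\ref{sec:margulis} we show that the sum of
$\|w\|^{-\delta}$ over nearby sheets has integral $O(\vol(Y))$ on compact
sets. This is the analogue of the main estimate in \cite[\S6]{OS}.

Step 2: The projections used in \cite{OS} become $w\mapsto w_1+sw_2$. These do
not preserve dimension, as the subspaces $\R v\times\R v$ show, so we need a
substitute for the projection theorem. Invariance under the geodesic flow
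forces the stable and unstable coordinates of a random point of $Y$ to be
nearly independent (Section~\ref{sec:indep}). Shearing two points with the same
unstable coordinate then shows that the magnifications of $Y$ are invariant
under a transverse translation (Section~\ref{sec:drift}). By the computation of
the algebraic hull by Eskin--Filip--Wright \cite{EFW}, they are invariant under
all translations. Hence the transverse dimension at almost every scale is $0$
or $d$. In Section~\ref{sec:profile} we use Step 1 to show that it can be $0$
only after the sheets have separated.

Step 3: Theorem~\ref{thm:dim} shows that the $\vol(Y)^{-1/d}$-neighborhood of
$Y$ has measure $\vol(Y)^{-o(1)}$. By the spectral gap of Avila--Gou\"ezel
\cite{AG}, a slightly larger neighborhood has almost full measure. Sarnak's
optimal lifting theorem \cite{Sarnak} ends in the same way.

Several ideas in Step 2 have a history. The independence of stable and
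unstable coordinates is a finitary form of the asymptotic product structure of
Barreira--Pesin--Schmeling \cite{BPS}. Limits of magnifications are used as in
Furstenberg \cite{Fu} and Hochman \cite{Ho}. The shearing argument goes back to
Ratner \cite{Ra}, and the use of a product structure to gain invariance is
reminiscent of the high entropy method of Einsiedler--Katok \cite{EK}.

\section{Preliminaries}\label{sec:prelim}

In this section we set up notation and state the results that we quote.

\textbf{Asymptotic notation.} Logarithms are to base $2$. The notation $A\ll B$
means $A=O(B)$. For a sequence of random variables, $O_P(1)$ means that it is
tight, and $o_P(t)$ means that its quotient by $t$ tends to $0$ in probability.
Levels of dyadic partitions are rounded to integers without comment.

\textbf{Covers.} We pass to a finite cover of the stratum which is a manifold,
and replace $\M$ by a component of the normalization of its preimage.
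Theorem~\ref{thm:dim} is understood on this manifold. The results quoted below
persist, because the lifted affine measure is ergodic, the group in (D) is
connected, and \cite{AG} allows finite covers. A curve outside the
self-intersection locus, which is a finite union of proper affine invariant
submanifolds, lifts to a closed orbit of comparable volume. The proofs in
Section~\ref{sec:proofs} have room for this bounded factor, so
Theorem~\ref{thm:main} and Corollary~\ref{cor:dense} descend.

\textbf{Period coordinates.} Since $\M$ has no rel, the cone over $\M$ is
locally modeled on $W\times W$, where $W$ is a symplectic subspace of real
absolute cohomology of dimension $2\,\mathrm{rank}(\M)$. A point of $\M$ is a
pair $x=(\alpha,\beta)$ with $\langle\alpha,\beta\rangle=1$, and $G$ acts on
pairs as on column vectors. We write $a_t=\mathrm{diag}(2^t,2^{-t})$, $k_\theta$
for the rotations, and $D=d+3=\dim\M$.

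Let $E_x=\mathrm{span}(\alpha,\beta)$, let $F_x$ be its symplectic complement
in $W$, and put
\[
\rf_x=F_x\oplus F_x\cong\mathrm{Hom}(E_x,F_x).
\]
The splitting $T_x\M=\mathfrak gx\oplus\rf_x$, where $\mathfrak g$ is the Lie
algebra of $G$, is $G$-invariant. The action on $\mathrm{Hom}(E_x,F_x)$ is by
parallel transport. For $w=(w_1,w_2)\in\rf_x$ we set
$\|w\|^2=\|w_1\|^2+\|w_2\|^2$, using the Hodge norm. This norm is
$\SO(2)$-invariant.

The distance on $\M$ comes from the continuous norm
$\sup_\gamma|v(\gamma)|/|x(\gamma)|$ on tangent vectors $v$, where $\gamma$ runs
over the saddle connections of $x$ \cite{AGY}. The definition gives
\begin{equation}\label{eq:lip}
\dist(gx,gy)\le\|g\|^2\,\dist(x,y).
\end{equation}

\textbf{Quoted results.}
\begin{enumerate}
\item[(A)] \cite[Cor.~2.5, Prop.~2.16]{EMM} There are countably many affine
invariant submanifolds in a stratum. Under the hypothesis of
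Theorem~\ref{thm:dim}, $\mu_i\to m$ weakly.

\item[(B)] \cite[Prop.~2.13]{EMM}, after Eskin--Masur and Athreya. There are
$b>0$ and an $\SO(2)$-invariant function $u\ge1$, bounded on compact sets and
with relatively compact sublevel sets, with the following property. For each
$0<\epsilon<1$ and all $t$ large in terms of $\epsilon$, the average of
$u(a_tk_\theta x)$ over $\theta$ is at most $\epsilon u(x)+b$ for all $x$.

\item[(C)] \cite[\S2]{Fo} There is a continuous function $\varphi:\M\to(0,1]$
such that, for a parallel class $v\in F_x$, the derivative of
$\log\|v\|_{a_tx}$ is at most $1-\varphi(a_tx)$ in absolute value. Hence
$\|gw\|\le\|g\|^2\|w\|$ on $\rf$, and for $t\ge0$
\begin{equation}\label{eq:forni}
\|a_tw\|\ge2^{\int_0^t\varphi(a_sx)ds}\|w_1\|,\qquad
\|a_{-t}w\|\ge2^{\int_0^t\varphi(a_{-s}x)ds}\|w_2\|.
\end{equation}

\item[(D)] \cite[Thm.~1.2]{EFW} The algebraic hull of the Kontsevich--Zorich
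cocycle on $W=E\oplus F$ over $(\M,m)$ is $\Sp(E)\times\Sp(F)$.

\item[(E)] \cite[Thm.~2.3]{AG} The action of $G$ on $L^2(m)$ has a spectral gap.
Thus, if $A_t$ is the averaging operator over $\SO(2)a_t\SO(2)$, there is
$\kappa_\M>0$ with
\begin{equation}\label{eq:gap}
\|A_tf\|_2\ll2^{-\kappa_\M t}\|f\|_2\qquad\text{whenever }\textstyle\int f\,dm=0 .
\end{equation}
\end{enumerate}

\textbf{Entropy and covering.} We write $H$, $I$ and $\KL$ for Shannon entropy,
mutual information and relative entropy. If $\nu'\le A\nu$ are probability
measures, then for finite partitions
\begin{equation}\label{eq:dom}
I_{\nu'}(\mathcal A;\mathcal A'\mid\mathcal C)\le
A\,I_\nu(\mathcal A;\mathcal A'\mid\mathcal C)+A+\log A .
\end{equation}
To see this, let $\nu^*$ agree with $\nu$ on $\mathcal C$ and be, on each atom of
$\mathcal C$, the product of the conditional marginals of $\nu$. Then
$I_\nu=\KL(\nu\|\nu^*)$ and $I_{\nu'}\le\KL(\nu'\|\nu^*)$, and the negative part
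of $\log(\nu/\nu^*)$ has $\nu$-integral at most $1$.

For a probability measure $\nu$ on $\R^N$ and $0<\rho\le\rho'$, summing over the
cubes of a grid of mesh comparable to $\rho$ gives
\begin{equation}\label{eq:cover}
\int\frac{\nu(B(z,\rho'))}{\nu(B(z,\rho))}\,d\nu(z)\ll(\rho'/\rho)^N .
\end{equation}
The ball in the denominator may be replaced by the grid cube containing $z$.
The same bounds hold on compact subsets of $\M$, with $N=D$.

\section{Sheets and Margulis functions}\label{sec:margulis}

In this section we show that the sheets of a Teichm\"uller curve are
polynomially separated at most points.

For $w\in\rf_x$, let $x+w$ be the point obtained by following the segment from
$(\alpha,\beta)$ to $(\alpha+w_1,\beta+w_2)$ in the cone over $\M$, when this is
possible, and rescaling to area one. Then $g(x+w)=gx+gw$, each side being defined
when the other is. For a Teichm\"uller curve $Y$ with invariant probability
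measure $\mu$, and for $x\in Y$, put
\[
I_Y(x)=\{w\in\rf_x\setminus\{0\}:x+w\in Y\}.
\]
Thus $gI_Y(x)=I_Y(gx)$.

Given a compact set $K$, there is $\rho_K>0$ such that for each $x\in K$ the map
\begin{equation}\label{eq:chart}
(g,w)\mapsto g(x+w),\qquad\|g-I\|\le\rho_K,\quad\|w\|\le\rho_K,
\end{equation}
is a chart, with bi-Lipschitz constant depending only on $K$. The curve $Y$ meets
this chart in \emph{sheets} $\{w=\mathrm{const}\}$, and on each of them $\mu$ is
Haar measure divided by $\vol(Y)$. So there are $O_K(\vol(Y))$ sheets.

\begin{prop}\label{prop:margulis}
For every compact $K\subset\M$ there are $\delta,\rho_0>0$ such that every
Teichm\"uller curve $Y\subset\M$ satisfies
\[
\int_K\ \sum_{w\in I_Y(x),\ \|w\|\le\rho_0}\|w\|^{-\delta}\,d\mu(x)\ll_K\vol(Y).
\]
\end{prop}

\begin{proof}
Let $u,b$ be as in (B). Let $\varphi_0>0$ be the infimum of $\varphi$ on
$\{u\le2(b+1)\}$, and put $c_0=\varphi_0/4$ and $c_1=c_0^2/32$. Enlarging $K$, we
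assume that it is $\SO(2)$-invariant and contains $\{u\le(b+1)/c_1\}$. By (B)
there is $t_K$ such that $u(a_sk_\theta x)$ has average at most $b+1$ whenever
$x\in K$ and $s\ge t_K$.

Let $t\ge t_K$ and $h=k_{\theta'}a_tk_\theta$, with independent uniform angles.
Then $h^{-1}$ has the same law as $h$, and for $x\in K$ we have $hx\in K$ with
probability at least $1-c_1$.

Let $x\in K$ and $0\ne w\in\rf_x$, and put $\psi=\log(\|hw\|/\|w\|)$. By (C),
$|\psi|\le2t$ and
\[
\psi\ge\int_0^t\varphi(a_sk_\theta x)\,ds+\log\frac{\|(k_\theta w)_1\|}{\|w\|}.
\]
The last term has expectation at least $-O(1)$. For $s\ge t_K$ the integrand is at
least $\varphi_0$ with probability at least $1/2$. So we can fix $t$, depending
only on $K$, with $\E\psi\ge c_0t$. Define $\delta$ by $\delta t\ln2=c_0/8$. Since
$e^{-z}\le1-z+z^2$ for $|z|\le1$,
\begin{equation}\label{eq:contract}
\E\|hw\|^{-\delta}\le(1-2c_1)\|w\|^{-\delta}.
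\end{equation}

Let $\Lambda$ be the measure on pairs $(x,w)$ obtained by integrating the counting
measure of $I_Y(x)$ against $\mu$. It is $G$-invariant. Put $\rho_0=2^{-2t}\rho_K$
and $f(x,w)=1_K(x)1_{\|w\|\le\rho_0}\|w\|^{-\delta}$. The integral
$\mathcal E=\int f\,d\Lambda$ is finite, because $Y$ is closed and has finitely
many sheets in each chart. By invariance and \eqref{eq:contract},
\begin{align*}
(1-c_1)\mathcal E&\le\E\int f(x,w)1_K(h^{-1}x)\,d\Lambda
=\E\int f(hx,hw)1_K(x)\,d\Lambda\\
&\le(1-2c_1)\int_{x\in K,\ \|w\|\le\rho_K}\|w\|^{-\delta}\,d\Lambda
\le(1-2c_1)\mathcal E+O_K(\vol(Y)).
\end{align*}
The proposition follows.
\end{proof}

\section{Typical points}\label{sec:typical}

From here to the end of Section~\ref{sec:profile} we fix a sequence $Y_i$ as in
Theorem~\ref{thm:dim}. We pass to subsequences freely and usually drop the index
$i$. By (A), $\mu=\mu_i$ converges to $m$. Since $m$ is smooth and a chart contains
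$O(\vol(Y_i))$ sheets,
\[
T=\log\vol(Y_i)\to\infty .
\]
Unless we say otherwise, $x$ is a random point with law $\mu$. We measure the
number of nearby sheets by
\[
\n(x,R)=\log\big(1+\#\{w\in I_Y(x):\|w\|\le2^{-R}\}\big).
\]

\begin{lem}\label{lem:count}
If $R\le R'$ tend to infinity with $i$, then
\begin{gather}
\log\mu(B(x,2^{-R}))=\n(x,R)-3R-T+O_P(1),\label{eq:mass}\\
0\le\n(x,R)-\n(x,R')\le d(R'-R)+O_P(1),\label{eq:slope}\\
T-dR-O_P(1)\le\n(x,R)\le T+O_P(1).\label{eq:range}
\end{gather}
\end{lem}

\begin{proof}
By tightness we may assume that $x$ lies in a fixed compact set. In the chart
\eqref{eq:chart}, the quantity $\log\mu(B(x,2^{-R}))+3R+T$ lies between
$\n(x,R+C)-C$ and $\n(x,R-C)+C$ for a constant $C$. By \eqref{eq:cover}, changing
the radius by a bounded factor changes the logarithm of the mass by $O_P(1)$. This
proves \eqref{eq:mass}. The remaining bounds follow from \eqref{eq:mass},
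\eqref{eq:cover} and the bound on the number of sheets.
\end{proof}

\begin{lem}\label{lem:hyp}
There is $0<c<1$ such that, whenever $t\to\infty$ with $i$, the following holds with
probability tending to $1$. For all $w\in\rf_x$,
\begin{equation}\label{eq:hyp}
\|w_1\|\le2^{-ct}\|a_tw\|\qquad\text{and}\qquad\|w_2\|\le2^{-ct}\|a_{-t}w\|.
\end{equation}
\end{lem}

\begin{proof}
Let $2c=\int\varphi\,dm$, and let $\varphi_t(x)$ be the average of $\varphi(a_sx)$
over $s\in[0,t]$. By invariance,
$\int|\varphi_t-2c|\,d\mu\le\int|\varphi_{t_0}-2c|\,d\mu+O(t_0/t)$. For fixed $t_0$
the right side tends to $\int|\varphi_{t_0}-2c|\,dm$. This is small for large $t_0$,
because the flow is ergodic for $m$. Negative times are treated alike, and
\eqref{eq:forni} finishes the proof.
\end{proof}

Write $A\lessapprox B$ for $A\le2^{o(T)}B$. Choose compact sets $K_i$ exhausting
$\M$ so slowly that $1/\rho_{K_i}$, and all the other geometric constants attached to
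$K_i$, are $\lessapprox1$. Then $\mu_i(K_i)\to1$. For $R$ comparable to $T$, let
$\Q_R$ be the partition consisting of $\M\setminus K_i$ and of the Voronoi cells in
$K_i$ of a maximal $2^{-R}$-separated subset of $K_i$. We call the latter atoms
\emph{cells}. There are $2^{O(T)}$ cells, and a ball of radius $\lessapprox2^{-R}$ meets
$\lessapprox1$ of them. Hence \eqref{eq:mass} gives
\begin{equation}\label{eq:cell}
\log\mu(\Q_R(x))=\n(x,R)-3R-T+o_P(T).
\end{equation}

\begin{lem}\label{lem:track}
Let $|t|\le R/4$. Suppose that $x,x'$ lie in one cell of $\Q_R$, and that so do
$a_tx,a_tx'$. Write $x'=g(x+w)$ in the chart \eqref{eq:chart}. Then $a_tx'$ has
coordinates $(a_tga_{-t},a_tw)$ in the chart at $a_tx$, and
\[
\|a_tga_{-t}-I\|\lessapprox2^{-R},\qquad\|a_tw\|\lessapprox2^{-R}.
\]
\end{lem}

\begin{proof}
We have $a_tx'=a_tga_{-t}(a_tx+a_tw)$, and both norms are $\lessapprox2^{-R/2}$. So
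this pair lies in the domain of the chart at $a_tx$. The bounds follow from
$\dist(a_tx,a_tx')\le2^{1-R}$.
\end{proof}

\section{Independence of the past and the future}\label{sec:indep}

In this section we show that, inside a small cell, the stable and unstable
coordinates of $x$ have little mutual information.

Near a point of $\M$, choose a linear functional $\lambda$ on $W$ which is positive on
$\alpha$ and $\beta$. Identify $\{\lambda=1\}$ with $\R^q$, where
$q=2\,\mathrm{rank}(\M)-1$, and put
\[
\xi=\alpha/\lambda(\alpha),\qquad\eta=\beta/\lambda(\beta),\qquad
\zeta=\log\lambda(\alpha).
\]
These are local coordinates on $\M$. A \emph{box} $\B$ is a product of three small
balls in them. The flow $a_t$ translates $\zeta$ and fixes $\xi$ and $\eta$. So the
normalized restriction $\mu_\B$ of $\mu$ to $\B$ is the product of a probability measure
$\nu$ on $\R^q\times\R^q$ with Lebesgue measure in $\zeta$. A sheet is described by the
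condition that $\xi$ and $\eta$ lie on a given line.

Let $\D_j$ be the partition of $\R^{2q}$ into cubes of side $2^{-j}$, taken from a
translate of the dyadic grid. Let $\xi_j$ and $\eta_j$ be the two factors of the cube
containing $(\xi,\eta)$, and put
\[
\mathcal I(R,t)=I_\nu(\xi_{R+t};\eta_{R+t}\mid\xi_R,\eta_R).
\]
Changing the translate changes $\mathcal I(R,t)$ by $O(1)$.

\begin{prop}\label{prop:indep}
Fix $r>0$. After passing to a subsequence, every box satisfies
\[
\lim_{j\to\infty}\ \limsup_{i\to\infty}\ \frac{\mathcal I(rT,\,c2^{-j}T)}{2^{-j}T}=0 .
\]
\end{prop}

\begin{proof}
Put $R=rT$ and $\Q=\Q_R$. Let $\Q^t$ be the partition according to the atom of $\Q$
containing $a_tx$, and put $f(t)=H_\mu(\Q^t\mid\Q)$. By invariance, $f(-t)=f(t)$ and
$f(2t)\le2f(t)$. Moreover
\[
H(\Q^t\vee\Q^{-t}\vee\Q)\ge H(\Q^t\vee\Q^{-t})=H(\Q)+f(2t),
\]
and therefore
\begin{equation}\label{eq:pf}
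I_\mu(\Q^t;\Q^{-t}\mid\Q)\le2f(t)-f(2t).
\end{equation}

Let $t=\tau T$ with $\tau=2^{-j}<r/4$. By \eqref{eq:lip} the image of a cell under $a_t$
meets $\lessapprox2^{2Dt}$ cells. The complement of $K_i$ contributes $o(1)\cdot O(T)$ to
$f$. So $f(t)\le2Dt+o(T)$. Pass to a subsequence along which $f(\tau T)/T$ converges to
some $\bar f(\tau)$ for all these $\tau$. The ratio $\bar f(\tau)/\tau$ is bounded and is
nondecreasing in $j$, so it converges. Hence
\begin{equation}\label{eq:lin}
2\bar f(\tau)-\bar f(2\tau)=o(\tau)\qquad\text{as }j\to\infty.
\end{equation}

Next we show that $\Q\vee\Q^t$ nearly determines $\xi_{R+ct}$. Suppose that $x,x'\in\B$ lie
in the same atom of $\Q\vee\Q^t$, that $a_tx\in K_i$, and that $x$ satisfies
\eqref{eq:hyp}. Write $x'=g(x+w)$. Lemma~\ref{lem:track} gives
$|g_{12}|\lessapprox2^{-R-2t}$ and $\|w_1\|\lessapprox2^{-R-ct}$. The first period of $x'$
is proportional to $g_{11}(\alpha+w_1)+g_{12}(\beta+w_2)$, so
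$|\xi(x')-\xi(x)|\lessapprox2^{-R-ct}$. The excluded points have measure $o(1)$. With
respect to $\mu_\B$ we obtain
\[
H(\xi_{R+ct}\mid\Q\vee\Q^t)=o(T),\qquad\text{and likewise}\qquad
H(\eta_{R+ct}\mid\Q\vee\Q^{-t})=o(T).
\]
As $\mu(\B)\to m(\B)>0$, Equations \eqref{eq:dom} and \eqref{eq:pf} now give
\[
I_{\mu_\B}(\xi_{R+ct};\eta_{R+ct}\mid\Q)\ll_\B2f(t)-f(2t)+o(T).
\]
On $\B$, each atom of $\Q$ meets $\lessapprox1$ cubes of level $R$ in the coordinates
$(\xi,\eta,\zeta)$, and conversely. So at a cost of $o(T)$ we may condition on
$(\xi_R,\eta_R,\zeta_R)$ instead of $\Q$. We may then drop $\zeta_R$, which is independent
of $(\xi,\eta)$. The proposition follows from \eqref{eq:lin}.
\end{proof}

\section{Sceneries and the algebraic hull}\label{sec:scenery}

A \emph{scenery} on a vector space is a Radon measure with $0$ in its support, considered
up to a positive scalar. Sceneries converge if suitable representatives converge vaguely.
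Fix a Riemannian metric on $\M$. For $x\in Y$, let $\sigma_{x,j}$ be the scenery on $T_x\M$
obtained by pulling back $\mu$ near $x$ under $v\mapsto\exp_x(2^{-j}v)$.

In this section $R$ and $t$ tend to infinity with $i$, and $j$ is a uniform integer in
$[R,R+t]$, independent of $x$. By \eqref{eq:cover} the laws of $(x,\sigma_{x,j})$ are tight.
We pass to a subsequence and call the limit $\mathbf P$. It projects to $m$. By
\eqref{eq:cover} and the Borel--Cantelli lemma, $\mathbf P$-almost every $\sigma$ has
polynomial growth on large balls.

Since $j\to\infty$, any smooth chart may be used in place of $\exp_x$, and a diffeomorphism
acts on limits through its derivative. Hence $\mathbf P$ is $G$-invariant. Also, almost every
$\sigma$ is invariant under translation by $\mathfrak gx$, because $\mu$ is $G$-invariant.

\begin{lem}\label{lem:hull}
For $\mathbf P$-almost every $(x,\sigma)$ the following holds. If $\sigma$ is invariant under
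translation along a line not contained in $\mathfrak gx$, then $\sigma$ is Lebesgue measure.
\end{lem}

\begin{proof}
Let $V(\sigma)\subset\rf_x$ be the largest subspace under which $\sigma$ is invariant. It is a
measurable and equivariant function of $(x,\sigma)$. We must show that it is almost surely $0$
or $\rf_x$. If not, then for some $0<\ell<d$ the bundle of $\ell$-planes in $\rf$ carries a
$G$-invariant probability measure. By ergodicity it projects to $m$.

A real algebraic group acts on the probability measures on a Grassmannian with locally closed
orbits and algebraic stabilizers \cite[\S3.2]{Zi}. By the cocycle reduction lemma
\cite[Lemma~5.2.11]{Zi} and (D), the group $\Sp(E)\times\Sp(F)$ therefore preserves a
probability measure on the $\ell$-planes in $\mathrm{Hom}(E,F)$. By Poincar\'e recurrence, each
unipotent one-parameter subgroup fixes the support of this measure pointwise. These subgroups
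generate the group, which acts irreducibly on $\mathrm{Hom}(E,F)$. This is a contradiction.
\end{proof}

Now fix a box $\B$. We choose the translate of the dyadic grid so that, for $z$ with law $\nu$,
\begin{equation}\label{eq:grid}
\big(2^R\dist(z,\partial\D_R(z))\big)^{-1}=O_P(1),\qquad
\big(2^j\dist(z,\partial\D_j(z))\big)^{-1}=O_P(1).
\end{equation}
This is possible because, for a uniformly random translate, the square roots of both quantities
have bounded expectation.

\begin{lem}\label{lem:product}
Assume $\mathcal I(R,t)=o(t)$. Let $x=(\xi,\eta,\zeta)$ and $x'=(\xi',\eta',\zeta')$ be random
points of $\B$, and let $j'$ be a random integer. Assume that the laws of $(x,j')$ and $(x',j')$
are at most a constant times the product of $\mu_\B$ and the law of $j$. Assume also that
\[
2^R(\eta'-\eta)=o_P(1),\qquad2^{j'}(\xi'-\xi)=O_P(1).
\]
Let $(\sigma,\sigma',v)$ be a limit in law of
$(\sigma_{x,j'},\sigma_{x',j'},2^{j'}(\xi'-\xi))$. Then almost surely
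\[
\sigma=\sigma_+\otimes\sigma_-\otimes\Leb,\qquad\sigma'=\sigma'_+\otimes\sigma'_-\otimes\Leb
\]
in the coordinates $(\xi,\eta,\zeta)$, and $\sigma'_+$ is proportional to the translate of
$\sigma_+$ by $-v$.
\end{lem}

\begin{proof}
For $C\in\D_R$, let $\nu_C^+$ and $\nu_C^-$ be the marginals of $\nu$ conditioned on $C$, and put
$\nu^*=\sum_C\nu(C)\,\nu_C^+\otimes\nu_C^-$. The relative entropy of $\nu$ with respect to
$\nu^*$ on $\D_{R+t}$ equals $\mathcal I(R,t)$. By Lemma~\ref{lem:compare} in the appendix, the
magnifications of $\nu$ and of $\nu^*$ at $(\xi,\eta)$ have the same limit. The same holds at
$(\xi',\eta')$, since a bounded density preserves convergence in probability.

We have $j'-R\to\infty$ in probability. By \eqref{eq:grid}, with probability tending to $1$ both
points lie in one cube $C\in\D_R$, at a distance from $\partial C$ much larger than $2^{-j'}$.
They also stay away from $\partial\B$ at this scale, since $m(\partial\B)=0$. So $\sigma$ and
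$\sigma'$ are limits of product measures, and hence are products. Their first factors are limits of
magnifications of the same measure $\nu_C^+$, centered at $\xi$ and at $\xi'$. This gives the last
claim.
\end{proof}

\section{Moving dimension into the expanding direction}\label{sec:drift}

The next proposition replaces the projection theorem. It shows that positive transverse dimension
on one range of scales forces full dimension on the range that follows.

\begin{prop}\label{prop:drift}
Fix $\delta>0$, $0<\theta<1$ and a box $\B$. Let $R,t\to\infty$ with $\mathcal I(R,t)=o(t)$. Let
$Z=Z_i\subset\B\cap Y_i$ be sets with $\mu(Z)$ bounded below, such that
\[
\n(x,R)-\n(x,R+\theta t)\ge\delta\theta t\qquad\text{for all }x\in Z .
\]
Then, along a subsequence, there are points $x\in Z$ with
\[
\n(x,R+\theta t)-\n(x,R+t)\ge d(1-\theta)t-o(t).
\]
\end{prop}

\begin{proof}
We first find many pairs of points with almost the same $\xi$ and different $\eta$. We then shear
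these pairs.

\textbf{Finding pairs.} Let $x$ have law $\mu(\cdot\mid Z)$, and let $\nu'\ll\nu$ be the law of
$(\xi,\eta)$. Its density is bounded. By \eqref{eq:mass} and \eqref{eq:cover}, for $\ell=R$ and for
$\ell=R+\theta t$,
\[
\log\nu'(\D_\ell(\xi,\eta))=\n(x,\ell)-2\ell-T+O_P(1).
\]
Conditional information is nonnegative, so the hypothesis on $Z$ gives
\[
H_{\nu'}(\xi_{R+\theta t},\eta_{R+\theta t}\mid\xi_R,\eta_R)\ge(2+\delta)\theta t-o(t).
\]
One of the two coordinates carries at least half of this entropy. The rest of the argument is
symmetric in $\xi$ and $\eta$, so we assume that it is $\eta$. By \eqref{eq:dom}, the bound
$\mathcal I(R,t)=o(t)$ also holds for $\nu'$. Therefore
\[
H_{\nu'}(\eta_{R+\theta t}\mid\eta_R,\xi_{R+t})\ge(1+\delta/2)\theta t-o(t).
\]
Fix a large integer $L$. We expand the left side by the chain rule in steps of $L$ levels, each of
which contributes at most $qL$. For large $i$ we find $\ell\in[R+\sqrt t,R+\theta t]$ with
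\begin{equation}\label{eq:step}
H_{\nu'}(\eta_{\ell+L}\mid\eta_\ell,\xi_{R+t})\ge(1+\delta/3)L .
\end{equation}

Let $x,x'$ have law $\mu(\cdot\mid Z)$, have the same value of $(\eta_\ell,\xi_{R+t})$, and be
conditionally independent given this value. The value determines the direction of $\eta-\xi$ up to
$O(2^{-\ell})$. Fix a line $e$ through $0$ in this approximate direction, and let $p$ be the
conditional probability that $\dist(\eta'-\eta,e)>2^{-\ell-L}$. Then some tube of radius
$2^{-\ell-L}$ parallel to $e$ has conditional mass at least $1-p$. This tube meets $O(2^L)$ subcubes of
$\eta_\ell$ of level $\ell+L$. So the conditional entropy of $\eta_{\ell+L}$ is at most $L+O(1)+pqL$.
If $L$ is large enough, \eqref{eq:step} gives $\E p\ge\delta/(4q)$.

We now condition on the event $\dist(\eta'-\eta,e)>2^{-\ell-L}$. Then $x$ and $x'$ lie in $Z$, their
laws are at most a constant times $\mu$, and $v_i=2^\ell(\eta'-\eta)$ satisfies
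\begin{equation}\label{eq:pair}
|\xi'-\xi|\ll2^{-R-t},\qquad|v_i|\ll1,\qquad\dist(v_i,\R(\eta-\xi))\ge2^{-L}-o(1).
\end{equation}

\textbf{Shearing.} For small $s$ put
\[
S_s(\xi,\eta,\zeta)=(\xi+s(\eta-\xi),\eta,\zeta).
\]
This map preserves every sheet and tends smoothly to the identity as $s\to0$. Haar measure on the
sheets is given by a smooth leafwise volume form that does not depend on $Y$. So $S_s$ preserves $\mu$
up to a density $1+O(s)$.

Let $j'$ be a uniform integer in $[R+\theta t,R+t]$ and let $\omega$ be uniform in $[0,1]$, independent
of each other and of $(x,x')$. Put
\[
s=2^{\ell-j'}\omega,\qquad y=S_sx,\qquad y'=S_sx'.
\]
Then $s\to0$ in probability, and we discard the event of probability $o(1)$ that $y$ or $y'$ leaves $\B$.
Given $j'$ and $\omega$, the laws of $y$ and $y'$ are at most a constant times $\mu$. By \eqref{eq:pair},
\[
2^{j'}(\xi'-\xi)=o_P(1),\qquad2^{j'}(\xi(y')-\xi(y))=\omega v_i+o_P(1).
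\]
The $\eta$-coordinates in either pair differ by $O(2^{-R-\sqrt t})$. So Lemma~\ref{lem:product} applies
to both $(x,x')$ and $(y,y')$.

Pass to a joint limit in law of $x$, $v_i$, $\omega$ and the four sceneries at level $j'$. Call the limits
of $v_i$, $\sigma_{x,j'}$ and $\sigma_{x',j'}$ respectively $v$, $\sigma$ and $\sigma'$. Since $s\to0$,
the sceneries at $y$ and $y'$ also have limits $\sigma$ and $\sigma'$. The first pair shows that
$\sigma'_+$ is proportional to $\sigma_+$. The second shows that $\sigma'_+$ is proportional to the
translate of $\sigma_+$ by $-\omega v$.

Now $\omega$ is uniform and independent of $(\sigma,v)$. The real numbers $a$ for which translation by $av$
preserves $\sigma_+$ up to a scalar thus form a closed subgroup of positive measure, which must be $\R$. The
scalar is a continuous character of $\R$. The law of $(x,\sigma)$ is at most a constant times $\mathbf P$, so
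$\sigma$ has polynomial growth, and the character is trivial.

Hence $\sigma$ is invariant along the line $\R(v,0,0)$. The space $\mathfrak gx$ is spanned by
$(\eta-\xi,0,0)$, $(0,\eta-\xi,0)$ and $(0,0,1)$, so by \eqref{eq:pair} it does not contain this line. By
Lemma~\ref{lem:hull}, $\sigma$ is almost surely Lebesgue measure.

\textbf{Counting.} It follows that
\[
\log\frac{\mu(B(x,2^{-j'}))}{\mu(B(x,2^{-j'-1}))}\to D\qquad\text{in probability.}
\]
These logarithms are nonnegative. Summing over $j'$ gives
\[
\log\frac{\mu(B(x,2^{-R-\theta t}))}{\mu(B(x,2^{-R-t}))}\ge D(1-\theta)t-o_P(t).
\]
Since $x\in Z$ and $D=d+3$, Equation~\eqref{eq:mass} completes the proof.
\end{proof}

\section{The dimension profile}\label{sec:profile}

In this section we follow the number of nearby sheets along a geodesic for a time comparable to $T$.

\begin{lem}\label{lem:profile}
Along a subsequence, the random variables $\n(a_{sT}x,rT)/T$, for $s\in\R$ and $r>0$, converge in
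finite-dimensional distributions to a random function $\Phi(s,r)$ which is stationary in $s$. Almost surely
$\Phi$ is Lipschitz, is nonincreasing and $d$-Lipschitz in $r$, and satisfies $\max\{0,1-dr\}\le\Phi\le1$ and
\begin{equation}\label{eq:evolve}
\Phi(s\pm\tau,r)\ge\max\{\Phi(s,r+2\tau),\ \Phi(s,r-2\tau)-2d\tau\}\qquad(0<2\tau<r).
\end{equation}
\end{lem}

\begin{proof}
Put $R=rT$ and $t=\tau T$. The map $w\mapsto a_{\pm t}w$ is a bijection from $I_Y(x)$ to $I_Y(a_{\pm t}x)$ of
norm at most $2^{2t}$. So
\begin{equation}\label{eq:first}
\n(a_{\pm t}x,R)\ge\n(x,R+2t).
\end{equation}
Next let $Q$ be a cell of $\Q_{R-2t}$, and consider the cells of $\Q_R$ that meet $a_{\pm t}Q$. The balls of
radius $2^{-R-1}$ about their centers are disjoint. By \eqref{eq:lip}, $a_{\mp t}$ maps these balls into the
$O(2^{-R+2t})$-neighborhood of $Q$. Since $m$ is invariant, there are $\lessapprox2^{2Dt}$ such cells. Hence
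\[
\log\mu(\Q_R(a_{\pm t}x))\ge\log\mu(\Q_{R-2t}(x))-2Dt-o_P(T).
\]
By \eqref{eq:cell} this says that $\n(a_{\pm t}x,R)\ge\n(x,R-2t)-2dt-o_P(T)$.

Now take a subsequence along which the variables with rational $s$ and $r$ converge jointly in law. The two
inequalities above and Lemma~\ref{lem:count} pass to the limit, and they show that the limit is Lipschitz. We
extend it by continuity. Convergence at real parameters follows from \eqref{eq:first} and monotonicity in $r$.
\end{proof}

\begin{lem}\label{lem:dichotomy}
Almost surely, $\partial_r\Phi\in\{0,-d\}$ almost everywhere, and $\Phi$ does not depend on $s$.
\end{lem}

\begin{proof}
Fix $r>0$. Suppose that, with probability $3p>0$, the derivative $\partial_r\Phi(0,r)$ exists and lies in
$(-d+\delta,-\delta)$ for some fixed $\delta>0$. Put $\theta=\delta/(2d)$ and $R=rT$. Let $t=c2^{-j}T$. If $j$
is large, and $i$ is large in terms of $j$, then the set of $x$ with
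\begin{equation}\label{eq:middle}
\n(x,R)-\n(x,R+\theta t)\ge\delta\theta t,\qquad\n(x,R)-\n(x,R+t)\le(d-\delta)t
\end{equation}
has measure at least $2p$.

Cover a compact set of measure at least $1-p$ by finitely many boxes. Pass to the subsequence of
Proposition~\ref{prop:indep}, and let $j$ tend to infinity slowly with $i$. Then $t\to\infty$ and
$\mathcal I(R,t)=o(t)$ in each of these boxes. Along a further subsequence, one box meets the set
\eqref{eq:middle} in a set $Z$ of measure bounded below. Proposition~\ref{prop:drift} gives points of $Z$ with
\[
\n(x,R)-\n(x,R+t)\ge(d-\delta/2)t-o(t),
\]
which contradicts \eqref{eq:middle}. The first claim now follows from stationarity and Fubini's theorem.

Consider a point at which $\Phi$ is differentiable and $\partial_r\Phi\in\{0,-d\}$. One of the two terms on the
right of \eqref{eq:evolve} is $\Phi(s,r)+o(\tau)$. Using both signs, we get $\partial_s\Phi=0$. As $\Phi$ is
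Lipschitz, it does not depend on $s$.
\end{proof}

From now on we write $\Phi(r)$. The last lemma is where the Margulis function enters.

\begin{lem}\label{lem:nogap}
For each $r>0$, the event $\{\Phi'(r)=0,\ \Phi(r)>0\}$ has probability zero.
\end{lem}

\begin{proof}
Suppose that $\{\Phi'(r)=0,\ \Phi(r)>\gamma\}$ has probability $4p>0$, where $\gamma>0$. Choose a compact $K$ with
$\mu(K)\ge1-p$ for all $i$, and let $\delta$ be given by Proposition~\ref{prop:margulis}. Put $S=2/(c\delta)$ and
$\epsilon=\gamma/(4S)$. Choose an integer $J$ so large that $\tau=S/J$ is less than $r/4$ and that
\[
\Phi(r)>\gamma,\qquad\Phi(r-\tau)-\Phi(r+3\tau)<\epsilon\tau
\]
hold together with probability at least $3p$. Put $R=rT$, $t=\tau T$ and $x_j=a_{jt}x$. Let $Z$ be the set of
$x\in K\cap Y$ such that:
\begin{enumerate}
\item $x_j\in K_i$ and $\n(x_j,R-t)-\n(x_j,R+3t)\le\epsilon t$ for all $|j|\le J$;
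\item $\mu(\Q_R(x))\ge2^{\gamma T-3R-T}$;
\item Equation~\eqref{eq:hyp} holds for the time $ST$;
\item $I_Y(x)$ contains no vector of norm at most $2^{-cST}$.
\end{enumerate}
By Proposition~\ref{prop:margulis}, (4) fails on a subset of $K$ of measure $O(2^{T-c\delta ST})=o(1)$. Since $\Phi$
does not depend on $s$, Equation~\eqref{eq:cell} and Lemma~\ref{lem:hyp} show that $\mu(Z)\ge p$ for large $i$. We
reach a contradiction by counting the itineraries $(\Q_R(x_j))_{|j|\le J}$ of points of $Z$.

\textbf{The number of itineraries.} By (2), there are at most $2^{3R+T-\gamma T}$ choices for $\Q_R(x_0)$. Let $Q$
be any cell, and let $Z_Q$ be the set of $y\in Q\cap Y$ with $\n(y,R-t)-\n(y,R+3t)\le\epsilon t$. In a chart
\eqref{eq:chart} centered in $Q$, choose a maximal family $y_1,\dots,y_N\in Z_Q$ whose $w$-coordinates are
$2^{-R-2t}$-separated. The sets of sheets counted by $\n(y_a,R+3t)$, for $1\le a\le N$, are disjoint. All of these
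sheets are counted by $\n(y_b,R-t)$ for each $b$. Taking $b$ to minimize $\n(y_b,R+3t)$ gives $N\le2^{\epsilon t}$.

Each point of $Z_Q$ is at distance $\lessapprox2^{-R-2t}$ from some $gy_a$ with $\|g-I\|\lessapprox2^{-R}$. Conjugation
by $a_{\pm t}$ stretches one direction of $G$ by $2^{2t}$ and stretches no other. By \eqref{eq:lip}, the set
$a_{\pm t}Z_Q$ therefore meets $\lessapprox2^{(2+\epsilon)t}$ cells. As $J$ is fixed and $Jt=ST$, the number of
itineraries is
\[
\lessapprox2^{3R+T-\gamma T+(4+2\epsilon)ST}.
\]

\textbf{The mass of one itinerary.} Let $x,x'\in Z$ have the same itinerary, and write $x'=g(x+w)$. Applying
Lemma~\ref{lem:track} repeatedly, we find that $a_{jt}w$ and $a_{jt}ga_{-jt}-I$ have norm $\lessapprox2^{-R}$ for all
$|j|\le J$. By (3), $\|w\|\lessapprox2^{-R-cST}$. Since $x+w\in Y$, condition (4) forces $w=0$. The bounds on $g$ confine
it to a set of Haar measure $\lessapprox2^{-3R-4ST}$. So the points of $Z$ with a given itinerary have measure
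$\lessapprox2^{-3R-4ST-T}$.

Multiplying the two bounds gives $\mu(Z)\lessapprox2^{-\gamma T+2\epsilon ST}=2^{-\gamma T/2}$. This contradicts
$\mu(Z)\ge p$.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
Every subsequence has a further subsequence with a limit $\Phi$ as in Lemma~\ref{lem:profile}. By
Lemmas~\ref{lem:dichotomy} and~\ref{lem:nogap} and Fubini's theorem, almost surely $\Phi'=-d$ almost everywhere on
$\{\Phi>0\}$. Also $\Phi$ is Lipschitz, nonincreasing and nonnegative, and $\Phi(r)\to1$ as $r\to0$. Hence
$\Phi(r)=\max\{1-dr,0\}$. This limit is deterministic, so $\n(x,rT)/T\to\max\{1-dr,0\}$ in probability along the whole
sequence. The theorem follows from \eqref{eq:mass}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the theorem fails for some $\varepsilon$. By (A) we can enumerate the proper affine invariant submanifolds
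of $\M$. Choose a curve $Y_i$ that violates the inequality and is contained in none of the first $i$ of them. Then
Theorem~\ref{thm:dim} applies. Put $T=\log\vol(Y_i)$ and $\rho=2^{-T/d}$.

By that theorem with $r=1/d$, there is a subset of $Y_i$ of measure at least $1/2$, inside a fixed compact set, on which
$\mu_i(B(x,\rho))\le\rho^D2^{o(T)}$. A maximal $\rho$-separated subset of it has at least $\rho^{-D}2^{-o(T)}$ points. So
the $\rho$-neighborhood $\Omega$ of $Y_i$ satisfies
\[
m(\Omega)\ge2^{-o(T)}.
\]
Let $t=\varepsilon T/2$ and $\Omega'=\{x:\dist(x,Y_i)>2^{2t}\rho\}$. This is the set in the statement of the theorem. By
\eqref{eq:lip} and the invariance of $Y_i$, no element of $\SO(2)a_t\SO(2)$ maps a point of $\Omega$ into $\Omega'$. Thus
$\langle A_t1_{\Omega'},1_\Omega\rangle=0$, and \eqref{eq:gap} gives
\[
m(\Omega)m(\Omega')\ll2^{-\kappa_\M t}\sqrt{m(\Omega)m(\Omega')}.
\]
Therefore $m(\Omega')\le\vol(Y_i)^{-\kappa_\M\varepsilon+o(1)}$. For large $i$ this contradicts the choice of $Y_i$.
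\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
Apply Theorem~\ref{thm:main} with $\varepsilon=1/(2d)$. Put $\M'=\M_\varepsilon$ and
$\kappa=\min\{\varepsilon,\kappa_\M\varepsilon/(2D)\}$. For $x\in K$ and small $\rho$ we have $m(B(x,\rho))\gg_K\rho^D$. So
if $\vol(Y)$ is large in terms of $K$, a ball about $x$ of radius $O_K(\vol(Y)^{-\kappa})$ has measure greater than
$\vol(Y)^{-\kappa_\M\varepsilon/2}$. It then contains a point within $\vol(Y)^{-\varepsilon}$ of $Y$. For curves of bounded
volume it is enough to note that, by (B), every $G$-orbit meets the relatively compact set $\{u\le b+1\}$.
\end{proof}

\begin{remark}
The orbit of a square-tiled surface is a Teichm\"uller curve. If the periods of the surface generate $\mathbb Z^2$, the volume
of this curve is comparable to the cardinality of the $\SL(2,\mathbb Z)$-orbit of the surface. Theorem~\ref{thm:main}
therefore applies to each such orbit separately, without any classification of the orbits.
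\end{remark}

\section{Appendix: Magnifications of measures with small relative entropy}

We prove the comparison used in Lemma~\ref{lem:product}. It holds for arbitrary measures on Euclidean space.

\begin{lem}\label{lem:compare}
Let $\nu,\nu^*$ be sequences of probability measures on $\R^N$, and let $t\to\infty$. Assume that the relative entropy of
$\nu$ with respect to $\nu^*$ on $\D_{R+t}$ is $o(t)$. Let $z$ have law $\nu$, let $j$ be an independent uniform integer in
$[R,R+t]$, and assume the second bound in \eqref{eq:grid}. Then there are random scalars $\lambda>0$ such that, for every
compactly supported Lipschitz function $f$,
\[
\frac{\nu(f_{z,j})-\lambda\,\nu^*(f_{z,j})}{\nu(B(z,2^{-j}))}\to0\quad\text{in probability},
\qquad\text{where }f_{z,j}(y)=f(2^j(y-z)).
\]
\end{lem}

\begin{proof}
Fix $L$, and put $C=\D_{j-L}(z)$ and $\lambda=\nu(C)/\nu^*(C)$. Let $P$ and $P^*$ be the distributions that $\nu$ and
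$\nu^*$, conditioned on $C$, induce on $\D_{j+L}$. Apply the chain rule for relative entropy along each residue class of
levels modulo $2L$. It shows that the sum of $\E\,\KL(P\|P^*)$ over $R+L\le j\le R+t-L$ is at most $2L\cdot o(t)$. By
Pinsker's inequality, $\|P-P^*\|_1\to0$ in probability. By \eqref{eq:cover}, the ratio $\nu(C)/\nu(B(z,2^{-j}))$ is $O_P(1)$
for fixed $L$.

Let $f$ be supported in $B(0,b)$, and let $L$ be large. Suppose that $B(z,(b+1)2^{-j})\subset C$. Approximating $f_{z,j}$ by a
function that is constant on the cubes of level $j+L$, we get
\[
|\nu(f_{z,j})-\lambda\,\nu^*(f_{z,j})|\ll_f2^{-L}\nu\big(B(z,(b+1)2^{-j})\big)+\|P-P^*\|_1\,\nu(C).
\]
Divide by $\nu(B(z,2^{-j}))$. By \eqref{eq:cover} the first term has expectation $O_f(2^{-L})$, and the second tends to $0$ in
probability. By \eqref{eq:grid}, the upper limit of the probability that the inclusion fails tends to $0$ as $L\to\infty$.
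Letting $L$ tend to infinity slowly finishes the proof.
\end{proof}

\end{document}
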